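\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\grad}{grad}

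\begin{document}

\title{Irreducible normal holonomy representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C29, 53B25; Secondary 17A40, 17B67}
\keywords{Normal holonomy, Lie triple system, standard enveloping Lie algebra, $s$-representation}

\begin{abstract}
The restricted normal holonomy group of a submanifold of a space form acts, up to a trivial summand, as the isotropy representation of a symmetric space. Heintze and Olmos realized in this way all the irreducible isotropy representations, with eleven exceptions.

It is proved here that none of these eleven occurs, even locally. This completes the classification of the restricted normal holonomy groups. Moreover, any submanifold with irreducible and non-transitive normal holonomy is shown to be foliated, near the generic points where its normal curvature is not zero, by conformal images of orbits of isotropy representations.
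\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected submanifold of a Riemannian space form, with normal bundle $\nu$, normal connection $\nabla^\perp$ and normal curvature $R^\perp$. The parallel transports along the null-homotopic loops at a point $x$ form the \emph{restricted normal holonomy group} $\Phi$. Olmos \cite{Olm} proved that there are decompositions
\[
\nu_x=\nu_0\oplus\nu_1\oplus\cdots\oplus\nu_l,\qquad \Phi=\Phi_1\times\cdots\times\Phi_l,
\]
where $\Phi_i$ acts trivially on $\nu_j$ for $j\neq i$, and acts on $\nu_i$ as an irreducible \emph{$s$-representation}, that is, as the isotropy representation of an irreducible symmetric space.

Such a representation is given by the action of $\fk$ on $\p$, where $\g=\fk\oplus\p$ is the Cartan decomposition of a noncompact simple real Lie algebra. (The complex simple Lie algebras, regarded as real ones, are included.) With the product $[[\xi,\eta],\zeta]$, the space $\p$ is a Lie triple system. In the terminology of Benito, Elduque and Mart\'in-Herce \cite{BEM}, it is an irreducible Lie-Yamaguti algebra with zero binary product, and $\g$ is its \emph{standard enveloping Lie algebra}. The Killing form $B$ restricts to a positive multiple of the inner product on $\p$, and
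\begin{equation}\label{eq:killing}
B(z,[\xi,\eta])=B([z,\xi],\eta)
\end{equation}
for $z\in\fk$ and $\xi,\eta\in\p$. Since $B|_\fk$ depends only on the representation, the representation determines $\g$.

The \emph{realization problem} asks for the converse of Olmos' theorem: which $s$-representations are normal holonomy representations? In 1992, Heintze and Olmos \cite{HO} computed the normal holonomy of the orbits of $s$-representations. They found there all the irreducible $s$-representations except those of the eleven Lie algebras
\begin{equation}\label{eq:eleven}
\begin{gathered}
\g_{2(2)},\quad \ff_{4(4)},\quad \ff_{4(-20)},\quad \fe_{6(2)},\quad \fe_{6(-14)},\quad \fe_{7(-5)},\quad \fe_{8(8)},\quad \fe_{8(-24)},\\
\g_2(\C),\quad \ff_4(\C),\quad \fe_8(\C).
\end{gathered}
\end{equation}
To our knowledge, all these cases have remained undecided (see \cite{CDO02} and the introduction of \cite{CD}). For $\ff_{4(-20)}$, which gives $\mathrm{Spin}(9)$ acting on $\R^{16}$, Tezlaff discarded some natural candidates among the focal manifolds of isoparametric hypersurfaces (see \cite{CDO02}).

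A related question is to describe the submanifolds whose normal holonomy is not transitive on the unit sphere, as Berger's theorem does for Riemannian holonomy. Results of this kind have been obtained for special classes: submanifolds with constant principal curvatures \cite{HOT,Tho}, complex submanifolds \cite{CDO11,DV}, and homogeneous or minimal submanifolds of maximal codimension \cite{OR}.

Here no hypothesis of homogeneity, completeness or analyticity will be made. It will be shown that \emph{none of the algebras in \eqref{eq:eleven} gives a factor of a normal holonomy representation} (Theorem \ref{th:main}). This is a consequence of a Berger type result for arbitrary submanifolds (Theorem \ref{th:leaves}).

Our approach has a parallel in \cite{BEM}, where an irreducible binary-ternary system is governed by its standard enveloping Lie algebra, and the multilinear maps attached to it are found as invariants in tensor products. In \cite[\S 2]{BEM} this produces the algebras $k[t]/(f)\otimes L$, with $L$ simple. In our situation, the shape operators will generate a quotient of a subalgebra of $\C[t]\otimes\g$, and the Codazzi equation will be studied inside tensor products of its modules.

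\medskip

The following notation will be in force. All submanifolds are smooth. The second fundamental form is $\alpha$, the shape operators are $A_\xi$, and
\[
S_\xi(X,Y,Z)=\la S_\xi(X)Y,Z\ra=\la(\nabla_X\alpha)(Y,Z),\xi\ra .
\]
This is symmetric in $X,Y,Z$ by the Codazzi equation. The kernel of the bracket $\Lambda^2\p\to\fk$ is denoted by $\cR$.

\begin{definition}
A submanifold is \emph{of type $\g$} if $R^\perp$ vanishes at no point and takes its values in a parallel subbundle of $\mathfrak{so}(\nu)$ whose fibers act on the normal spaces as $\fk$ acts on $\p$.
\end{definition}

The next result turns the problem into an algebraic one.

\begin{proposition}\label{pr:basic}
If the $s$-representation of $\g$ is a factor of the restricted normal holonomy of a submanifold of a space form, then there is a submanifold of type $\g$ in a sphere. Moreover, at any point of a submanifold of type $\g$, and for any $\sum_i\xi_i\wedge\eta_i\in\cR$ and any tangent vector $X$,
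\begin{gather}
\sum_i[A_{\xi_i},A_{\eta_i}]=0,\label{eq:rel}\\
\sum_i\bigl([A_{\xi_i},S_{\eta_i}(X)]-[A_{\eta_i},S_{\xi_i}(X)]\bigr)=0.\label{eq:drel}
\end{gather}
\end{proposition}

\begin{proof}
On the universal cover, the factor gives a parallel subbundle $\nu'$ whose curvature is not zero at some point. Restrict to a small neighborhood of this point. The normal connection is conformally invariant, so the ambient space may be taken to be Euclidean. The points $x+\eta$, with $\eta\in\nu_x$ short and orthogonal to $\nu'_x$, form a submanifold with tangent spaces $(\nu'_x)^\perp$. Its normal bundle, with its connection, is the pull-back of $\nu'$. Hence it is of type $\g$, and so is its stereographic image in a sphere.

By \eqref{eq:killing}, $\cR$ is the annihilator of $\fk\subseteq\mathfrak{so}(\p)$, so it defines a parallel subbundle of $\Lambda^2\nu$. The Ricci equation $\la R^\perp(X,Y)\xi,\eta\ra=\la[A_\xi,A_\eta]X,Y\ra$ gives \eqref{eq:rel}, and \eqref{eq:drel} is its covariant derivative.
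\end{proof}

Section 2 studies equations \eqref{eq:rel} and \eqref{eq:drel} by means of the enveloping Lie algebra. Section 3 reviews the examples provided by orbits. In Section 4 these examples are shown to give all the possible representations.

\section{Shape operators and the enveloping Lie algebra. Initial reductions}

Three families have to be set aside. They all appear among the examples in Section 3.

\begin{definition}
The Lie algebra $\g$ will be called \emph{rigid} if it is not isomorphic to any of $\mathfrak{so}(n,1)$, $\mathfrak{su}(n,1)$, $\mathfrak{sp}(n,1)$. That is, either $\g$ has real rank at least $2$, or $\g=\ff_{4(-20)}$.
\end{definition}

Throughout this section $\g$ is rigid. Consider the Lie algebra
\[
\fu=t\,\p_\C\oplus t^2\fk_\C\oplus t^3\p_\C\oplus t^4\fk_\C\oplus\cdots\ \subseteq\ \C[t]\otimes_\C\g_\C .
\]

\begin{theorem}\label{th:presentation}
The complex Lie algebra $\fu$ is generated by $t\,\p_\C$, with defining relations $\sum_i[t\xi_i,t\eta_i]=0$ for $\sum_i\xi_i\wedge\eta_i\in\cR$.
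\end{theorem}

\begin{proof}
Let $\tilde\fu$ be the graded Lie algebra with these generators and relations. The algebra $\fk_\C$ acts on it by derivations, and the natural map $\tilde\fu\to\fu$ is bijective in degrees $1$ and $2$.

Let $\fn_0$ be the sum of the positive root spaces of $\fk_\C$. Then $\fn_0\ltimes\fu$ is the positive part of an affine Kac-Moody algebra, with Chevalley generators $e_i$ of degrees $s_i\in\{0,1\}$ \cite[Theorems 8.5 and 8.6]{Kac}. The nodes with $s_i=1$ are as in one of the following cases:
\begin{enumerate}
\item[(a)] two nodes with label $1$ in an untwisted diagram;
\item[(b)] one node with label $2$ in an untwisted diagram;
\item[(c)] one node with label $1$ in a diagram $X_N^{(2)}$;
\item[(d)] the affine node of an untwisted diagram.
\end{enumerate}
Case (d) is that of a complex $\g$, where $\fu\cong t\C[t]\otimes_\C\g$.

By \cite[Theorem 9.11]{Kac}, the algebra $\fn_0\ltimes\fu$ is defined by the Serre relations $(\ad e_i)^{1-a_{ij}}e_j=0$, of degree $s_j+(1-a_{ij})s_i$. This degree exceeds $2$ only if the diagram is $A_1^{(1)}$, or two nodes of degree $1$ are adjacent, or a node of degree $1$ is adjacent to a longer one. The affine diagrams show that this happens only as follows. In (a), for adjacent nodes of $A_n^{(1)}$, where $\g=\mathfrak{su}(n,1)$. In (b), for the short node of $B_n^{(1)}$ and the neighbors of the end nodes of $C_n^{(1)}$, where $\g=\mathfrak{so}(2n,1)$ or $\mathfrak{sp}(n-1,1)$. In (c), for the end nodes of $D_{n+1}^{(2)}$, where $\g=\mathfrak{so}(2n+1,1)$. In (d), for $A_1^{(1)}$, where $\g=\mathfrak{so}(3,1)$.

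As $\g$ is rigid, all the Serre relations have degree at most $2$, so they hold in $\fn_0\ltimes\tilde\fu$. Hence the natural map $\fn_0\ltimes\tilde\fu\to\fn_0\ltimes\fu$ has a graded homomorphic section. This section is onto, because its image contains the elements of degrees $0$ and $1$.
\end{proof}

Therefore, a family of operators on a complex vector space, linear in $\xi\in\p$ and satisfying \eqref{eq:rel}, is the same thing as a $\fu$-module. The action of $t\xi$ will be written $\xi v$. All modules will be finite dimensional.

Note that $\fu$ is a Lie algebra over $\C[t^2]$. Any quotient $\pi\colon\fu\to\fq$ with trivial center inherits this structure. Indeed, $\pi(x)=0$ implies $[\pi(t^2x),\pi(y)]=[\pi(x),\pi(t^2y)]=0$ for all $y$, so that $\pi(t^2x)=0$. If $\fq$ is finite dimensional and simple, then $t^2$ acts on it as a scalar $\gamma$ by Schur's Lemma, and $\gamma\ne0$ because $\fu/t^2\fu$ is nilpotent. Thus $\fq$ is a quotient of $\fu/(t^2-\gamma)\fu$, which is isomorphic to $\g_\C$ through $t\mapsto\sqrt\gamma$.

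Now let $V$ be an irreducible $\fu$-module. The image of $\fu$ in $\mathfrak{gl}(V)$ is reductive, and its center consists of scalars. Hence $V=V_1\otimes\cdots\otimes V_l$, and $\xi\in\p$ acts as
\begin{equation}\label{eq:evaluation}
\chi(\xi)+\sqrt{\gamma_1}\,\rho_1(\xi)+\cdots+\sqrt{\gamma_l}\,\rho_l(\xi).
\end{equation}
Here $\rho_j$ is a nontrivial irreducible representation of $\g_\C$ on $V_j$, $\gamma_j\neq0$, and $\chi(\xi)=\tr_V(\xi)/\dim V$. The linear form $\chi$ will be called the \emph{mean} of $V$, and the numbers $\gamma_j$ its \emph{parameters}. There is at least one parameter if $\dim V>1$. Multiplying the action of $\p$ by $c\ne0$ multiplies the mean by $c$ and the parameters by $c^2$.

This description and the next lemma are variants of known facts on evaluation modules and their extensions \cite{NSS,NS}.

\begin{lemma}\label{le:modules}
Let $V$ and $V'$ be irreducible $\fu$-modules.
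\begin{enumerate}
\item[(i)] The mean of any irreducible submodule of $V\otimes V'$ is the sum of the means of $V$ and $V'$. If $V$ and $V'$ have no common parameter, then $V\otimes V'$ is irreducible, and its parameters are those of $V$ and those of $V'$.
\item[(ii)] Assume that $V$ has nonzero mean, or two different parameters. Let $\sigma\colon\p\to V$ be a linear map with
\begin{equation}\label{eq:cocycle}
\sum_i\bigl(\xi_i\sigma(\eta_i)-\eta_i\sigma(\xi_i)\bigr)=0\quad\text{for all }\sum_i\xi_i\wedge\eta_i\in\cR .
\end{equation}
Then there is a unique $v\in V$ such that $\sigma(\xi)=\xi v$ for all $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), subtract the means from the actions. The images $\fl$ and $\fl'$ of $\fu$ are then semisimple. So is the image of $\fu$ in $\fl\oplus\fl'$, as its radical projects to zero in both summands. Hence it acts with zero trace on any submodule. If there is no common parameter, some polynomial in $t^2$ acts as $1$ on $\fl$ and as $0$ on $\fl'$. The image is then the whole $\fl\oplus\fl'$, and (i) follows.

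In (ii) the module $V$ is not trivial, which gives the uniqueness. Let $\fl$ be the image of $\fu$ in $\mathfrak{gl}(V)$. By \eqref{eq:cocycle} and Theorem \ref{th:presentation}, the map $t\xi\mapsto(\xi|_V,\sigma(\xi))$ extends to a homomorphism $\fu\to\fl\ltimes V$. Let $\fq$ be its image. The submodule $\fq\cap V$ is either $0$ or $V$. In the first case $\fq$ is the graph of a cocycle $\fl\to V$. This is a coboundary, because $\fl$ either is semisimple or contains the identity, and we are done.

In the second case $\fq=\fl\ltimes V$. Any nonzero ideal of $\fq$ contains $V$, and the center is trivial. Hence $t^2$ acts on $\fq$. Its generalized eigenspaces are ideals, so it has a single eigenvalue $\gamma$, and $\gamma\ne0$ since $\fq$ is not nilpotent. Then $\fq=t^2\fq$. As $t^2\fu\subseteq[\fu,\fu]$, both $\fq$ and $\fl$ are perfect. Thus $V$ has mean zero and $\gamma$ is its only parameter, a contradiction.
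\end{proof}

Let now $T$ be a Euclidean vector space with symmetric operators $A_\xi$ and symmetric trilinear forms $S_\xi$, linear in $\xi\in\p$, which satisfy \eqref{eq:rel} and \eqref{eq:drel}. A \emph{block} is a minimal nonzero subspace $E$ invariant under all the $A_\xi$, so $T$ is an orthogonal sum of blocks. The \emph{mean} of $E$ is the vector $m\in\p$ with $\la m,\xi\ra=\tr_E(A_\xi)/\dim E$. The module $E_\C$ is irreducible or the sum of two conjugate irreducible modules. Since the $A_\xi$ have real eigenvalues, these have mean $\la m,\cdot\,\ra$, and they have dimension $1$ only if $\dim E=1$.

\begin{proposition}\label{pr:codazzi}
Under these assumptions:
\begin{enumerate}
\item[(i)] For any block $E$ with $\dim E>1$ there is a vector $H\in T$ such that
\[
S_\xi(Y)Y=(\lambda-A_\xi)H
\]
for any $\xi\in\p$ and any unit vector $Y\in E$ with $A_\xi Y=\lambda Y$.
\item[(ii)] Let $E_1$, $E_2$ be blocks of mean zero, and $E_3$ a block of nonzero mean. If $X_i\in E_i$, $A_\xi X_i=\lambda_iX_i$ and $\lambda_1\neq\lambda_2$, then $S_\xi(X_1,X_2,X_3)=0$.
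\end{enumerate}
\end{proposition}

\begin{proof}
Identify the trilinear forms with $T\otimes T\otimes T$, and let $A^{(j)}_\xi$ be $A_\xi$ acting on the $j$th factor. For any real numbers $c_1,c_2,c_3$, the symmetric operators
\[
D_\xi=c_1A^{(1)}_\xi+c_2A^{(2)}_\xi+c_3A^{(3)}_\xi
\]
make the complexification of this space a completely reducible $\fu$-module. By \eqref{eq:drel} and the symmetry of $S_\xi$, the map $\xi\mapsto S_\xi$ satisfies \eqref{eq:cocycle} for $(c_1,c_2,c_3)=(1,-1,0)$ and for $(1,0,-1)$. Condition \eqref{eq:cocycle} is linear in the action, so it holds \emph{whenever $c_1+c_2+c_3=0$}. The same is true for the restriction of $S_\xi$ to any product of three invariant subspaces.

For (ii), take $(c_1,c_2,c_3)=(s,1-s,-1)$, with $s\lambda_1+(1-s)\lambda_2=\lambda_3$. All the irreducible summands of $(E_1\otimes E_2\otimes E_3)_\C$ have nonzero mean. By Lemma \ref{le:modules}, $S_\xi=D_\xi\Psi$ on $E_1\times E_2\times E_3$ for some $\Psi$, and $(D_\xi\Psi)(X_1,X_2,X_3)=0$ by the choice of $s$.

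For (i), work on $E\otimes E\otimes T$ with $(c_1,c_2,c_3)=(1+s,-1,-s)$. Let $\Gamma$ be the finite set of parameters occurring in $T_\C$. For all but finitely many $s$, the sets $(1+s)^2\Gamma$, $\Gamma$ and $s^2\Gamma$ are pairwise disjoint and do not contain $0$. Then any irreducible summand has two different parameters, so there is a unique $\Psi(s)$ with $S_\xi=D_\xi\Psi(s)$ for all $\xi$. By Cramer's rule, $\Psi(s)$ is a real rational function of $s$. Expand it as $\Psi(s)=\sum_{j\ge-k}\Psi_js^j$, with $k\geq1$.

The coefficient of $s^{-k}$ gives $(A^{(1)}_\xi-A^{(2)}_\xi)\Psi_{-k}=0$. That is,
\[
\Psi_{-k}(Y,Y',X)=\la C_XY,Y'\ra ,
\]
where the endomorphism $C_X$ of $E$ commutes with all the $A_\xi$. If $Y,Y'\in E$ are eigenvectors of $A_\xi$ with the same eigenvalue $\lambda$, and $A_\xi X=\lambda'X$, then
\begin{equation}\label{eq:diagonal}
S_\xi(Y,Y',X)=s(\lambda-\lambda')\Psi(s)(Y,Y',X).
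\end{equation}
Suppose that $k\geq2$, and fix $\xi$ such that $A_\xi$ is not scalar on $E$. For any eigenvector $X$ there is an eigenvalue $\lambda\ne\lambda'$ on $E$. By \eqref{eq:diagonal}, $C_X$ vanishes on the corresponding eigenspace, so $C_X=0$ by Schur's Lemma. Hence $\Psi_{-k}=0$.

We may then take $k=1$, and \eqref{eq:diagonal} gives $S_\xi(Y,Y,X)=(\lambda-\lambda')\la C_XY,Y\ra$. The symmetric part of $C_X$ commutes with all the $A_\xi$, so it is a scalar. This scalar is linear in $X$, and writing it as $\la H,X\ra$ proves (i).
\end{proof}

\section{Examples of irreducible normal holonomy representations}

The material in this section is known, and it rests on the following result. By the \emph{diagram} of a real semisimple Lie algebra we mean the Dynkin diagram of its restricted roots, together with their multiplicities \cite[Chapter X]{Hel}.

\begin{theorem}[Heintze and Olmos \cite{HO}]\label{th:HO}
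Let $\g'=\fk'\oplus\p'$ be a noncompact simple Lie algebra, and let $v\ne0$ lie in a closed Weyl chamber of $\p'$. The restricted normal holonomy representation of the orbit of $v$ in $\p'$ is the slice representation of the connected isotropy group of $v$. Its nontrivial part is the $s$-representation whose diagram is formed by the simple roots vanishing on $v$, and the dimension of its trivial part is the number of remaining simple roots.
\end{theorem}

Hence, if the diagram of $\g$ is obtained by deleting one node from that of $\g'$, some orbit in the unit sphere of $\p'$ has the $s$-representation of $\g$ as its restricted normal holonomy in that sphere.

\subsection{Classical examples}

\begin{example}\label{ex:classical}
For $\g=\mathfrak{sl}_n(\mathbb F)$, with $\mathbb F=\R$, $\C$ or $\mathbb H$, take $\g'=\mathfrak{sl}_{n+1}(\mathbb F)$. Any other classical $\g$ is defined by a nondegenerate bilinear or sesquilinear form, and $\g'$ is obtained by adding a hyperbolic plane to the form. In particular, this covers the algebras which are not rigid.
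\end{example}

\subsection{Exceptional examples}

\begin{example}\label{ex:exceptional}
The Tits-Kantor-Koecher algebra of the Albert algebra and the Lie algebra of the $56$-dimensional symplectic triple system (see \cite[\S 3]{BEM}) give the inclusions $E_6\subset E_7\subset E_8$. Among their real forms are the chains
\[
\fe_{6(6)}\subset\fe_{7(7)}\subset\fe_{8(8)},\quad
\fe_{6(-26)}\subset\fe_{7(-25)}\subset\fe_{8(-24)},
\]
and there is also the complex chain $\fe_6(\C)\subset\fe_7(\C)\subset\fe_8(\C)$. Each step adds one node to the diagram. In the second chain the diagrams are $A_2\subset C_3\subset F_4$, with multiplicities $(8,8)$, $(8,8,1)$ and $(8,8,1,1)$. This realizes six of the seventeen exceptional noncompact simple Lie algebras. The other eleven are those in \eqref{eq:eleven}.
\end{example}

\begin{lemma}\label{le:maximal}
Let $\g\neq\ff_{4(-20)}$ be one of the algebras in \eqref{eq:eleven}. Then its diagram is not obtained by deleting a node from the diagram of a simple Lie algebra.
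\end{lemma}

\begin{proof}
Except for $\fe_{6(-14)}$, the restricted root system is $G_2$, $F_4$ or $E_8$, and these are not proper subdiagrams of a connected Dynkin diagram. For $\fe_{6(-14)}$ it is $BC_2$, and the roots $\varepsilon_1\pm\varepsilon_2$ have multiplicity $6$. The larger system would be $BC_3$. This occurs only for $\mathfrak{su}(n,3)$, $\mathfrak{sp}(n,3)$ and $\mathfrak{so}^*(14)$, where that multiplicity is $2$, $4$ and $4$.
\end{proof}

\section{Classification}

Let $\g$ be rigid, and let $M\subseteq S^N$ be a submanifold of type $\g$. The aim is to find inside $M$, after a conformal change, a submanifold with \emph{constant principal curvatures}. This means that $A_\xi$ has constant eigenvalues whenever $\xi$ is parallel along a curve.

Conformal changes are best handled in the light cone of the Lorentz space $\R^{N+1,1}$. A \emph{lift} of $M$ will be an immersion $F(x)=e^{w(x)}(1,x)$, together with a parallel orthogonal splitting $\operatorname{span}(F,F')\oplus\nu$ of its normal bundle. Here $F'$ is null, $\la F,F'\ra=-1$, and $\nu$ is isomorphic, as a Euclidean bundle with connection, to the normal bundle of $M$. The normal field $F$ is parallel, and hence so is $F'$. The basic example is $F=(1,x)$, $F'=\frac12(1,-x)$.

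Give $M$ the metric induced by $F$, and identify $TM$ with $dF(TM)$. The derivative $\partial$ of $\R^{N+1,1}$ satisfies
\begin{equation}\label{eq:structure}
\begin{gathered}
\partial_X\xi=-A_\xi X+\nabla^\perp_X\xi,\qquad \partial_XF'=-PX,\\
\partial_XY=\nabla_XY+\alpha(X,Y)+\la X,Y\ra F'-\la PX,Y\ra F,
\end{gathered}
\end{equation}
where $\xi$ and $\alpha$ take values in $\nu$, and $P$ is the shape operator of $F'$. By the Codazzi and Ricci equations, $S_\xi$ and $\nabla P$ are totally symmetric, $P$ commutes with all the $A_\xi$, and \eqref{eq:rel} and \eqref{eq:drel} hold. So Proposition \ref{pr:codazzi} applies to any lift. For orthonormal $X,Y$, the Gauss equation is
\begin{equation}\label{eq:gauss}
\la R(X,Y)Y,X\ra=\la PX,X\ra+\la PY,Y\ra+\la\alpha(X,X),\alpha(Y,Y)\ra-|\alpha(X,Y)|^2 .
\end{equation}

A \emph{component} of $T_xM$ is the sum $U$ of all the blocks isomorphic to a given one. Their common mean is denoted by $m_U$. The component is \emph{umbilical} if its blocks are lines. As $R^\perp\neq0$, there are non-umbilical components. For these define $u_U$ by
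\[
e^{2u_U}=\sum_i\tr_U\bigl(A_{\xi_i}-\la m_U,\xi_i\ra\bigr)^2 ,
\]
where $\{\xi_i\}$ is an orthonormal basis of $\nu_x$.

A vector $\xi\in\nu$ is \emph{regular} if the multiplicities of the eigenvalues of $A_\xi$ are constant near $\xi$ in the total space of $\nu$. For regular $\xi$, differentiating the equation $A_\xi Y=\lambda Y$ shows that
\begin{equation}\label{eq:scalar}
S_\xi(Z,\cdot,\cdot)\ \text{is a multiple of the metric on each eigenspace of }A_\xi .
\end{equation}

We work on a small connected open set on which the following conditions hold:
\begin{enumerate}
\item[(R1)] The components are smooth distributions, each of them umbilical everywhere or nowhere.
\item[(R2)] Any two means $m_U$, $m_{U'}$ agree everywhere or nowhere.
\item[(R3)] Each normal space contains a regular vector, and hence an open set of them.
\item[(R4)] The eigenvalues of $P$ have constant multiplicities, for each of the finitely many lifts used below.
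\end{enumerate}
Such sets cover a dense open subset of $M$, by semicontinuity. For (R1), restrict to a set where the unital associative algebra generated by the $A_\xi$, and then the symmetric part of its center, have constant dimension. The components are the eigenspaces of a generic local section of the latter.

\begin{lemma}\label{le:gradient}
Let $U$ be a non-umbilical component, and put $H_U=\grad u_U$.
\begin{enumerate}
\item[(i)] If $\xi$ is regular and $Y\in U$ is a unit vector with $A_\xi Y=\lambda Y$, then $S_\xi(Y)Y=(\lambda-A_\xi)H_U$.
\item[(ii)] $\nabla^\perp_Xm_U=\la H_U,X\ra m_U-\alpha(X,H_U)$ for all $X$.
\item[(iii)] If $H_U=0$ and $\xi$ is parallel along a curve, then $A_\xi|_U$ has constant eigenvalues.
\item[(iv)] If $\mu$ is an eigenvalue function of $P|_U$, then $\grad\mu=(\mu-P)H_U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proposition \ref{pr:codazzi} attaches a vector to each block in $U$. Let $H$ and $H'$ be two of these vectors, and take a regular $\xi$ such that $A_\xi$ is not scalar on $U$. By \eqref{eq:scalar}, $(\lambda-A_\xi)(H-H')=0$ for two different values of $\lambda$, so $H=H'$. Thus (i) holds with $H$ in place of $H_U$.

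Let $\xi$ be parallel along a curve with velocity $X$. Computing with a basis of eigenvectors which lie in blocks,
\begin{equation}\label{eq:traces}
\begin{split}
X\bigl(\tr_UA_\xi^k\bigr)&=k\tr_U\bigl(A_\xi^{k-1}S_\xi(X)\bigr)\\
&=k\tr_U(A_\xi^k)\la H,X\ra-k\tr_U(A_\xi^{k-1})\la A_\xi H,X\ra .
\end{split}
\end{equation}
The cases $k=1,2$ show that $f=\tr_U(A_\xi-\la m_U,\xi\ra)^2$ satisfies $Xf=2\la H,X\ra f$. Hence $H=H_U$, which proves (i). Now (ii) is the case $k=1$ of \eqref{eq:traces}, and (iii) follows from \eqref{eq:traces} too.

For (iv), let $Y\in U$ be a unit vector with $PY=\mu Y$ and $A_\xi Y=\lambda Y$, with $\xi$ regular and $A_\xi$ not scalar on $U$. Differentiate $[A_\xi,P]=0$ along $Y$ and apply the result to $Y$. Since $(\nabla_YP)Y=\grad\mu$, this gives $(\lambda-A_\xi)\grad\mu=(\mu-P)S_\xi(Y)Y$. By (i),
\[
(\lambda-A_\xi)\bigl(\grad\mu-(\mu-P)H_U\bigr)=0 .
\]
The space $U\cap\ker(P-\mu)$ contains a block, so this holds for two different values of $\lambda$, and (iv) follows.
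\end{proof}

Condition (R4) was used only in (iv). Item (ii) allows us to normalize the lift with respect to a single non-umbilical component $U$, as is done with the whole tangent space in M\"obius geometry \cite{Wang}. Write $u$, $m$, $H$ for $u_U$, $m_U$, $H_U$, and set
\[
F_U=e^uF,\qquad \xi_U=\xi+\la m,\xi\ra F .
\]
Then $dF_U(Z)=e^u(Z+\la H,Z\ra F)$, and Lemma \ref{le:gradient}(ii) gives
\[
\partial_X\xi_U=-dF_U\bigl(e^{-u}(A_\xi-\la m,\xi\ra)X\bigr)+(\nabla^\perp_X\xi)_U .
\]
Hence the $\xi_U$ form a parallel normal subbundle of $F_U$, orthogonal to $F_U$, and we have a new lift. Its shape operators are $e^{-u}(A_\xi-\la m,\xi\ra)$, so the components and the regular vectors do not change. For the new lift, $m_U=0$, $u_U=0$ and $H_U=0$. The same formulas show that normalizing first with respect to $U$ and then with respect to $U'$ produces $F_{U'}$.

By Lemma \ref{le:gradient}(iv), the operator $P$ of the lift $F_U$ has constant eigenvalues on $U$. Fix a non-umbilical component $U$ and one of these eigenvalues, written $\kappa/2$. \emph{If some choice gives $\kappa\neq0$, make such a choice.} From now on the lift is $F=F_U$. Let $T^0$ be the sum of the components of mean zero, and let
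\[
\cD=T^0\cap\ker\bigl(P-\tfrac\kappa2\bigr).
\]
This is a smooth distribution, invariant under $P$ and all the $A_\xi$, and $\cD\cap U\ne0$. By Lemma \ref{le:gradient}(ii),
\begin{equation}\label{eq:null}
A_\xi H_{U'}=0\quad\text{for all $\xi$ and all non-umbilical }U'\subseteq T^0 .
\end{equation}
In particular, these vectors $H_{U'}$ lie in $T^0$.

\begin{lemma}\label{le:autoparallel}
The distribution $\cD$ is integrable, with totally geodesic leaves.
\end{lemma}

\begin{proof}
If $X,Y$ are sections of $\ker(P-\kappa/2)$, then $\la(\nabla_ZP)X,Y\ra=0$ for all $Z$, because $\kappa$ is constant. Hence $(P-\kappa/2)\nabla_XY=-(\nabla_XP)Y=0$. It remains to see that $\nabla_XY\in T^0$ for sections $X,Y$ of $T^0$.

We claim that $S_\xi(X,Y,Z)=0$ for $X,Y\in T^0$ and $Z\perp T^0$. By linearity, it may be assumed that $\xi$ is regular and that $X,Y,Z$ are unit eigenvectors of $A_\xi$, each in a block. If $X$ and $Y$ have different eigenvalues, Proposition \ref{pr:codazzi}(ii) applies. Otherwise $S_\xi(X,Y,Z)=\la X,Y\ra S_\xi(Y,Y,Z)$ by \eqref{eq:scalar}. If the component of $Y$ is not umbilical, this is zero by Lemma \ref{le:gradient}(i) and \eqref{eq:null}. If it is umbilical, then $Y$ extends to a field with $\alpha(Y,\cdot)=0$, and so $(\nabla_Z\alpha)(Y,Y)=0$. This proves the claim.

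For $X\in T^0$, let $\Theta\colon T^0\to(T^0)^\perp$ send $Y$ to the projection of $\nabla_XY$. The claim says that $\Theta A_\xi=A_\xi\Theta$ for all $\xi$. No block in $T^0$ is isomorphic to a block in $(T^0)^\perp$, so $\Theta=0$.
\end{proof}

\begin{lemma}\label{le:constant}
If $\xi$ is parallel along a curve, then $A_\xi|_\cD$ has constant eigenvalues.
\end{lemma}

\begin{proof}
First let $Y$ be any gradient field with $A_\xi Y=0$ for all $\xi$. Differentiating, $S_\xi(Y)=-A_\xi\circ\nabla Y$. These three operators are symmetric, so $A_\xi$ commutes with $\nabla Y$ and with $S_\xi(Y)$. In particular $\nabla Y$ preserves any non-umbilical component $U'$. By \eqref{eq:scalar} and Lemma \ref{le:gradient}(i), $S_\xi(Y)=\la H_{U'},Y\ra A_\xi$ on $U'$ for regular $\xi$, and hence for all $\xi$. The $A_\xi$ have no common kernel in $U'$, so
\begin{equation}\label{eq:hessian}
\nabla_XY=-\la H_{U'},Y\ra X\qquad\text{for }X\in U'.
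\end{equation}
The field $\nabla_YY=\frac12\grad|Y|^2$ is again a gradient annihilated by all the $A_\xi$. Since $H_U=0$, \eqref{eq:hessian} gives $\nabla_XY=\nabla_X\nabla_YY=0$ for any section $X$ of $U$. Therefore
\begin{equation}\label{eq:flatplane}
\la R(X,Y)Y,X\ra=-\la\nabla_{[X,Y]}Y,X\ra=-\la\nabla_XY,[X,Y]\ra=0 .
\end{equation}

Now let $U'$ be a non-umbilical component with $U'\cap\cD\neq0$. By \eqref{eq:null}, the above applies to $Y=H_{U'}$. Also $PY=\frac\kappa2Y$ by Lemma \ref{le:gradient}(iv). For a unit vector $X\in U\cap\cD$, \eqref{eq:gauss} and \eqref{eq:flatplane} give $\kappa|Y|^2=0$.

Suppose that $\kappa=0$, and write $u=u_{U'}$. As $m_{U'}=0$, the lift $F_{U'}=e^uF$ has second null normal $e^{-u}(F'+Y+\frac12|Y|^2F)$. Let $X\in U'\cap\cD$. Then $X\perp Y$, $PX=0$ and $\nabla_XY=-|Y|^2X$. By \eqref{eq:structure}, the derivative of this null normal along $X$ is $-\frac12e^{-2u}|Y|^2dF_{U'}(X)$. So the operator $P$ of $F_{U'}$ has the eigenvalue $\frac12e^{-2u}|Y|^2$ on $U'$. By our choice of $\kappa$, this eigenvalue is zero.

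In either case $H_{U'}=0$, and Lemma \ref{le:gradient}(iii) applies to $U'$. On the umbilical blocks in $\cD$ all the $A_\xi$ vanish, so the proof is complete.
\end{proof}

The next argument is a version of Cartan's fundamental formula \cite{Car}.

\begin{lemma}\label{le:positive}
The constant $\kappa$ is positive.
\end{lemma}

\begin{proof}
Restrict all tensors to a leaf of $\cD$. Fix a point and a normal vector $\xi$ such that $A_\xi$ is not scalar on $\cD$. Let $\lambda_a$ be its distinct eigenvalues and $\cD_a$ its eigenspaces. Take unit vectors $X\in\cD_a$ and $Y\in\cD_b$ with $a\ne b$, and let $Z_c$ be the projection of $S_\xi(X)Y$ on $\cD_c$. Since the eigenvalues are constant, differentiating the eigenvector equation twice along geodesics gives $Z_a=Z_b=0$ and
\[
\la(\nabla^2_{X,X}\alpha)(Y,Y),\xi\ra=-2\sum_{c\ne a,b}\frac{|Z_c|^2}{\lambda_b-\lambda_c},
\]
together with the same formula with $(X,a)$ and $(Y,b)$ interchanged. On the other hand, by the Codazzi equation, the Ricci identity and the Ricci equation,
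\begin{multline*}
\la(\nabla^2_{X,X}\alpha)(Y,Y)-(\nabla^2_{Y,Y}\alpha)(X,X),\xi\ra\\
=(\lambda_b-\lambda_a)\bigl(\la R(X,Y)Y,X\ra-|\alpha(X,Y)|^2\bigr).
\end{multline*}
With \eqref{eq:gauss}, this yields
\[
\kappa+\la\alpha(X,X),\alpha(Y,Y)\ra-2|\alpha(X,Y)|^2=\sum_{c\neq a,b}\frac{2|Z_c|^2}{(\lambda_a-\lambda_c)(\lambda_b-\lambda_c)} .
\]
Sum over the ordered pairs $(X,Y)$ of vectors of an orthonormal eigenbasis which lie in different eigenspaces. The right-hand sides add up to zero, because $S_\xi$ is symmetric and the cyclic sum of $(\lambda_a-\lambda_c)^{-1}(\lambda_b-\lambda_c)^{-1}$ vanishes. Let $h_a$ be the trace of $\alpha$ on $\cD_a$. Then $\sum_ah_a=0$, since all the blocks in $\cD$ have mean zero. Hence
\[
\kappa\sum_{a\ne b}\dim\cD_a\dim\cD_b=\sum_a|h_a|^2+2\sum_{(X,Y)}|\alpha(X,Y)|^2 .
\]
This is positive, as $\la h_a,\xi\ra=\lambda_a\dim\cD_a$ is not zero for some $a$.
\end{proof}

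Two known facts will be needed (see also \cite{BCO}). Let $Q$ be a connected submanifold of a unit sphere with constant principal curvatures, and let $r$ be the codimension of the principal orbits of its restricted normal holonomy group in the normal space. Then $Q$ is an open part of a compact isoparametric submanifold of codimension $r$ in the sphere, or of one of its focal manifolds \cite{HOT,Ter}. Moreover:
\begin{enumerate}
\item[(F1)] If $r\ge2$ and $Q$ is full and locally irreducible in Euclidean space, then $Q$ is an open part of an orbit of an irreducible $s$-representation (Thorbergsson \cite{Tho}).
\item[(F2)] If $r=1$ and $Q$ is not a hypersurface, then the eigenvalues of $A_\xi$, for any unit normal $\xi$, are the numbers $\cot(j\pi/g)$ with $0<j<g$, where $g\in\{2,3,4,6\}$ (M\"unzner \cite{Mun}).
\end{enumerate}

\begin{theorem}\label{th:leaves}
Let $\g$ be a rigid Lie algebra of real rank $r$, and let $M\subseteq S^N$ be a submanifold of type $\g$. Then $r\geq2$. Moreover, near any point of a dense open subset, $M$ has a foliation with the following properties:
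\begin{enumerate}
\item[(i)] Up to a conformal transformation of $S^N$, each leaf $Q$ is an open part of an orbit of an irreducible $s$-representation of rank $r+1$ on a subspace $V\subseteq\R^{N+1}$.
\item[(ii)] The normal bundle of $Q$ in the unit sphere of $V$ is the restriction of the normal bundle of $M$, and its restricted holonomy is the $s$-representation of $\g$.
\end{enumerate}
In particular, this applies to the open set where $R^\perp\ne0$ in any submanifold of $S^N$ whose restricted normal holonomy is irreducible and not transitive.
\end{theorem}

\begin{proof}
Let $Q$ be a leaf of $\cD$. By \eqref{eq:structure} and Lemma \ref{le:autoparallel}, the vector $b=F'+\frac\kappa2F$ and the subspace $W=\operatorname{span}(F,F')\oplus\cD\oplus\nu$ are constant along $Q$. Since $\la b,b\ra=-\kappa<0$, the space $V=W\cap b^\perp$ is Euclidean. The map $F-b/\kappa$ immerses $Q$ in the sphere of radius $1/\sqrt\kappa$ of $V$, with normal bundle $\nu$ and shape operators $A_\xi|_\cD$. A Lorentz transformation which takes $b$ to the time axis induces a conformal transformation of $S^N$, and this takes $Q$ to that immersion, rescaled to radius $1$. There $Q$ has constant principal curvatures, by Lemma \ref{le:constant}.

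The normal holonomy algebra of $Q$ is contained in $\fk$. Suppose that $z=\sum_i[\xi_i,\eta_i]\in\fk$ is $B$-orthogonal to $R^\perp(X,Y)$ for all $X,Y\in\cD_x$. By \eqref{eq:killing} and the Ricci equation, $t^2z\in\fu$ acts trivially on $\cD_x$. As $\cD\cap U\ne0$, \eqref{eq:evaluation} shows that $z$ lies in the kernel of a nontrivial representation of $\g_\C$. Since $\g$ is simple, $z=0$. Hence the normal holonomy algebra of $Q$ is the whole $\fk$, and its principal orbits have codimension $r$.

If $r=1$, then $\g=\ff_{4(-20)}$. In the Satake diagram of $\g$, the only white node is the short end node. So there is an element $\xi\in\p$ on which this short simple root takes the value $1$, while the other simple roots vanish. The highest short root takes the value $2$ on $\xi$. Any nontrivial irreducible module for $F_4$ has $0$ and all the short roots among its weights. By \eqref{eq:evaluation} with $\chi=0$, both $\sqrt{\gamma_1}$ and $2\sqrt{\gamma_1}$ are eigenvalues of $A_\xi$ on $\cD\cap U$. But by (F2) the quotient of two nonzero eigenvalues is $\pm1$, $\pm3$ or $\pm\frac13$, a contradiction.

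Thus $r\geq2$. If $Q$ were not full in $V$, or were locally a product, it would have a nonzero local parallel normal field in the sphere. This is impossible, since its normal curvature spans $\fk$ at each point. Now (F1) applies, and the rank of the $s$-representation is $r+1$ by Theorem \ref{th:HO}. The last assertion holds because the non-transitive irreducible $s$-representations are those of rank at least $2$.
\end{proof}

The solution of the realization problem follows.

\begin{theorem}\label{th:main}
A connected group $\Phi$ of orthogonal transformations is the restricted normal holonomy group of a submanifold of a space form if and only if, up to a trivial summand, it acts as a product of irreducible $s$-representations, none of which belongs to one of the eleven Lie algebras in \eqref{eq:eleven}.
\end{theorem}

\begin{proof}
A restricted normal holonomy group is a product of irreducible $s$-representations, up to a trivial summand, by \cite{Olm}. Suppose that a factor belongs to an algebra $\g$ in \eqref{eq:eleven}. Then $\g$ is rigid, and Proposition \ref{pr:basic} gives a submanifold of type $\g$. By Theorem \ref{th:leaves}, $\g\ne\ff_{4(-20)}$. By Theorems \ref{th:leaves} and \ref{th:HO}, the diagram of $\g$ is obtained by deleting one node from the diagram of a simple Lie algebra. This contradicts Lemma \ref{le:maximal}.

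Conversely, for any $\g$ not in \eqref{eq:eleven}, Examples \ref{ex:classical} and \ref{ex:exceptional} give an orbit in a sphere whose restricted normal holonomy is the $s$-representation of $\g$. The cone over it, without the vertex, has the same restricted normal holonomy in Euclidean space. Products of these cones, placed in a larger Euclidean space if necessary, give all the groups in the statement.
\end{proof}

Olmos and Ria\~no-Ria\~no proved that a submanifold $M^n$ of a sphere, $n\ge3$, of codimension $\frac12n(n+1)-1$ and with irreducible non-transitive restricted normal holonomy, is a Veronese submanifold if it is homogeneous, or complete and minimal \cite[Theorems A and C]{OR}. They noted that conformal images prevent the removal of these hypotheses. There is no other obstruction.

\begin{corollary}
Let $M^n$, $n\geq3$, be a connected submanifold of codimension $\frac12n(n+1)-1$ in a sphere, with irreducible non-transitive restricted normal holonomy. Then $M$ is conformally congruent to an open part of the Veronese submanifold.
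\end{corollary}

\begin{proof}
At a point where $R^\perp\neq0$, take a block $E$ with $\dim E>1$. By \eqref{eq:evaluation}, the map which sends $\xi$ to the traceless part of $A_\xi|_E$ is injective. Counting dimensions, $E=T_xM$ and this map is onto the traceless symmetric operators. Hence $P$ is scalar, conditions (R1)--(R4) hold near $x$, and $\cD=TM$. By Theorem \ref{th:leaves} and \cite[Theorem A]{OR}, a neighborhood of $x$ lies in a conformal image of the Veronese submanifold.

These images are compact, connected and analytic, so a connected component of the set $\{R^\perp\ne0\}$ lies in just one of them. There $|R^\perp|$ has a positive lower bound. Hence that connected component is closed, and it is all of $M$.
\end{proof}

\section*{Concluding remarks}

Theorem \ref{th:main} says that arbitrary submanifolds have no more irreducible normal holonomy representations than the orbits of $s$-representations. In terms of Lie triple systems, $\p$ occurs exactly when the diagram of its standard enveloping Lie algebra can be enlarged by one node to that of another simple Lie algebra.

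The foliation in Theorem \ref{th:leaves} cannot be dispensed with. Cones and cylinders over a submanifold of type $\g$ are again of type $\g$, so the leaves may have any codimension in $M$. Some hypothesis on $\g$ is needed too. For $\g=\mathfrak{so}(n,1)$ the space $\cR$ is zero, and \eqref{eq:rel} imposes no condition on the shape operators. Nothing is claimed here about the geometry of the submanifolds of types $\mathfrak{su}(n,1)$ and $\mathfrak{sp}(n,1)$, for which the Serre presentation involves relations of degree greater than $2$.

\begin{thebibliography}{CDO11}

\bibitem[BEM]{BEM} P.~Benito, A.~Elduque and F.~Mart\'in-Herce, \emph{Irreducible Lie-Yamaguti algebras}, J. Pure Appl. Algebra \textbf{213} (2009), 795--808.

\bibitem[BCO]{BCO} J.~Berndt, S.~Console and C.~Olmos, \emph{Submanifolds and holonomy}, second edition, CRC Press, Boca Raton, 2016.

\bibitem[Car]{Car} \'E.~Cartan, \emph{Familles de surfaces isoparam\'etriques dans les espaces \`a courbure constante}, Ann. Mat. Pura Appl. \textbf{17} (1938), 177--191.

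\bibitem[CD]{CD} S.~Console and A.~J. Di~Scala, \emph{Parallel submanifolds of complex projective space and their normal holonomy}, Math. Z. \textbf{261} (2009), 1--11.

\bibitem[CDO02]{CDO02} S.~Console, A.~J. Di~Scala and C.~Olmos, \emph{Holonomy and submanifold geometry}, Enseign. Math. \textbf{48} (2002), 23--50.

\bibitem[CDO11]{CDO11} S.~Console, A.~J. Di~Scala and C.~Olmos, \emph{A Berger type normal holonomy theorem for complex submanifolds}, Math. Ann. \textbf{351} (2011), 187--214.

\bibitem[DV]{DV} A.~J. Di~Scala and F.~Vittone, \emph{Mok's characteristic varieties and the normal holonomy group}, arXiv:1503.01941.

\bibitem[HO]{HO} E.~Heintze and C.~Olmos, \emph{Normal holonomy groups and $s$-representations}, Indiana Univ. Math. J. \textbf{41} (1992), 869--874.

\bibitem[HOT]{HOT} E.~Heintze, C.~Olmos and G.~Thorbergsson, \emph{Submanifolds with constant principal curvatures and normal holonomy groups}, Internat. J. Math. \textbf{2} (1991), 167--175.

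\bibitem[Hel]{Hel} S.~Helgason, \emph{Differential geometry, Lie groups, and symmetric spaces}, Academic Press, New York, 1978.

\bibitem[Kac]{Kac} V.~G. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[M\"un]{Mun} H.~F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren I, II}, Math. Ann. \textbf{251} (1980), 57--71, and \textbf{256} (1981), 215--232.

\bibitem[NS]{NS} E.~Neher and A.~Savage, \emph{Extensions and block decompositions for finite-dimensional representations of equivariant map algebras}, Transform. Groups \textbf{20} (2015), 183--228.

\bibitem[NSS]{NSS} E.~Neher, A.~Savage and P.~Senesi, \emph{Irreducible finite-dimensional representations of equivariant map algebras}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2619--2646.

\bibitem[Olm]{Olm} C.~Olmos, \emph{The normal holonomy group}, Proc. Amer. Math. Soc. \textbf{110} (1990), 813--818.

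\bibitem[OR]{OR} C.~Olmos and R.~Ria\~no-Ria\~no, \emph{Normal holonomy of orbits and Veronese submanifolds}, J. Math. Soc. Japan \textbf{67} (2015); arXiv:1306.2225.

\bibitem[Ter]{Ter} C.-L. Terng, \emph{Submanifolds with flat normal bundle}, Math. Ann. \textbf{277} (1987), 95--111.

\bibitem[Tho]{Tho} G.~Thorbergsson, \emph{Isoparametric foliations and their buildings}, Ann. of Math. \textbf{133} (1991), 429--446.

\bibitem[Wan]{Wang} C.~P. Wang, \emph{Moebius geometry of submanifolds in $S^n$}, Manuscripta Math. \textbf{96} (1998), 517--534.

\end{thebibliography}

\end{document}
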